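\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Q{{\mathbf Q}}
\def\P{{\mathbf P}}
\def\1{{\mathbf 1}}
\def\cC{{\mathcal C}}
\def\cV{{\mathcal V}}
\def\cO{{\mathcal O}}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corA}{Corollary A'}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\begin{document}

\title[Density of unstabilizable maps]{Zariski density of unstabilizable maps and of transcendental dynamical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rational selfmap of projective space that contracts no hypersurface is algebraically stable. We consider the maps of a given large degree that contract a given hypersurface to a given point. A very general such map is still stable. We show that the ones that cannot be made stable on any birational model are nevertheless Zariski dense. In dimension at least three, even the ones with transcendental dynamical degree are Zariski dense.
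\end{abstract}

\maketitle

\section*{Introduction}

A dominant rational selfmap $f$ of a normal projective variety is (algebraically) \emph{stable} if no iterate sends a hypersurface into the indeterminacy set of $f$; see~\cite{Si}. On a $\Q$-factorial variety this means that $(f^n)^*=(f^*)^n$ on divisor classes. The dynamical degree $\lambda_1(f)=\lim\deg(f^n)^{1/n}$ is then an algebraic number. Much of the study of invariant currents and measures begins by looking for a \emph{stable model}, that is, a birational conjugate of $f$ that is stable. Let us call $f$ \emph{unstabilizable} if no iterate of $f$ has a stable model on any normal projective variety.

Stable models exist, at least for an iterate, for birational surface maps~\cite{DF}, for polynomial maps of $\C^2$~\cite{FJ}, and for many monomial maps~\cite{Fa,JW}. They do not always exist. Favre~\cite{Fa} found monomial counterexamples, which Diller and Lin~\cite{DL} extended to maps preserving a two-form, and Birkett~\cite{Bi} found an unstabilizable skew product. Bell, Diller and Jonsson~\cite{BDJ} constructed a map of $\P^2$ with transcendental dynamical degree; birational examples in higher dimensions followed in~\cite{BDJK}. Each of these maps preserves a fibration or, up to a constant, a logarithmic volume form. It is thus natural to hope that unstabilizable maps are confined to special subvarieties of parameter space, where they could be classified.

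We show that this is not so. Fix an irreducible hypersurface $E\subseteq\P^m$ of degree $e$ and a point $q\notin E$, over $\C$. Let $\cV_d$ be the irreducible family of maps of degree $d$ that contract $E$ to $q$. A very general member of $\cV_d$ is stable on $\P^m$, with $\lambda_1=d$; see Lemma~\ref{family}.

\begin{thmA}
Let $m=2$. For all sufficiently large $d$, the unstabilizable maps are Zariski dense in $\cV_d$.
\end{thmA}

A plane map that contracts no curve is stable. Theorem~A gives a converse at the level of Zariski closures.

\begin{corA}
For every $e$ there exists $d_0$ with the following property. If $d\ge d_0$, then every selfmap of $\P^2$ of degree $d$ that contracts an irreducible curve of degree $e$ lies in the Zariski closure of the set of unstabilizable maps of degree $d$.
\end{corA}

In higher dimensions we obtain a stronger conclusion.

\begin{thmB}
Let $m\ge3$. For all sufficiently large $d$, the maps with transcendental dynamical degree $\lambda_1$ are Zariski dense in $\cV_d$. In particular, so are the unstabilizable maps.
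\end{thmB}

Hence no Zariski open condition on $\cV_d$ guarantees the existence of a stable model or, when $m\ge3$, the algebraicity of $\lambda_1$. Note that $\cV_d$ is a large family: its codimension is $O(d^{m-1})$ in the space of all maps of degree $d$, whose dimension is of order $d^m$. For what remains true of degree growth without stability, see the recent work of Hu~\cite{Hu}.

The degree must be large in both theorems, and we do not treat families of birational maps. We also do not know whether Theorem~B holds for $m=2$.

\medskip
The proofs use only singularities that a general member of $\cV_d$ already has, namely folds and simple base points. In suitable local coordinates, each of these acts on the weights of a monomial valuation by a simple piecewise linear rule. We call such a rule a \emph{move}, and an eventually periodic sequence of moves a \emph{program}. If long orbits of $f$ join the singularities to each other, and match up their coordinates to finite order, then the orbit of the valuation $\ord_E$ executes the program. The main step is Theorem~C in Section~\ref{sec:family}, which says that every program is executed by a Zariski dense subset of $\cV_d$.

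To prove it, we let each connecting orbit spend a long time $n$ near each of several repelling fixed points. The multipliers raised to the power $n$ behave like independent variables, and with enough fixed points these variables control all the jets involved. Theorem~A then follows from a program that runs an expanding interval map. Theorem~B follows from a program that runs a billiard whose bounce times grow geometrically, together with a theorem of Mahler.

Several ingredients have antecedents. Expanding dynamics on valuations was used as an obstruction to stability in~\cite{Bi}. The comparison of valuations in Section~\ref{sec:A} is in the spirit of~\cite{GR}. Expressing $\lambda_1$ through a power series attached to the orbit of a contracted hypersurface is the strategy of~\cite{BDJ,BDJK}. The first step of Section~\ref{sec:connect} is a form of the classical inclination lemma~\cite{PM}.

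Section~\ref{sec:family} introduces programs and states Theorem~C. Section~\ref{sec:connect} contains the connecting lemma, which is applied in Section~\ref{sec:C} to prove Theorem~C. Theorems~A and~B are proved in Sections~\ref{sec:A} and~\ref{sec:B}.

\section{Contracted hypersurfaces and programs}\label{sec:family}

For a dominant map $f$ and a valuation $v$ on the function field, set $(f_*v)(\varphi)=v(\varphi\circ f)$. Thus $f$ is stable on a model $X$ if and only if $f$ is regular at the center of $f^n_*\ord_D$, for every prime divisor $D\subseteq X$ and every $n\ge0$. The iterates of a stable map are stable.

\subsection{The family}
Choose general affine coordinates with origin $q$, and let $S$ be an irreducible equation of $E$. We identify $\cV_d$ with the vector space of tuples $(P,R)=(P_1,\dots,P_m,R)$ of polynomials with $\deg P_i\le d-e$ and $\deg R\le d$. The corresponding map is
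\[
f=(SP_1/R,\dots,SP_m/R).
\]
Assume $d>e$ and homogenize in these degrees. Let $\cV_d^\circ$ be the dense Zariski open set where $S\nmid R$ and the $P_i$ have no common zero on $E\cup\{R=0\}$. For $f\in\cV_d^\circ$, the degree is $d$ and the base ideal is $\mathfrak b=(S,R)$.

For $w\in\R_{>0}^m$, let $\nu_w$ denote the monomial valuation with weights $w$ in a given system of local coordinates. Write $\1=(1,\dots,1)$.

\begin{lma}\label{family}
If $f\in\cV_d^\circ$, then $f$ is dominant, $E$ is the only hypersurface that it contracts, and $f_*\ord_E$ is the valuation $\nu_\1$ at $q$. A very general $f\in\cV_d$ is stable on $\P^m$.
\end{lma}
\begin{proof}
Let $C\not\subseteq E$ be an irreducible curve. On its normalization, $\mathfrak b$ cuts out a divisor of degree at most $e\deg C<d\deg C$, so $f|_C$ is nonconstant. This gives the first two claims. The third holds because the $P_i$ define a finite morphism $E\to\P^{m-1}$. It follows that $f$ is stable when the orbit of $q$ avoids the zeros of $\mathfrak b$. This is a countable intersection of Zariski open conditions, all satisfied when $f(q)=q$.
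\end{proof}

\subsection{Crosses}
Fix an integer $k\ge1$. A \emph{cross} at a point is an ordered $m$-tuple of $k$-jets of smooth, mutually transverse hypersurfaces through that point. Local coordinates determine a cross, and local biholomorphisms act on crosses. Call $w$ \emph{$k$-bounded} if $\max w_i\le k\min w_i$.

\begin{lma}\label{cross}
If $w$ is $k$-bounded, then $\nu_w$ depends only on the cross determined by the coordinates.
\end{lma}
\begin{proof}
If $x$ and $x'$ define the same cross, then $x_i'$ is a unit times $x_i$, plus terms of order at least $k+1$. Hence $\nu_w(x_i')\ge w_i$, which gives $\nu_w\ge\nu'_w$. The situation is symmetric.
\end{proof}

\subsection{Moves and programs}
A \emph{move} is one of the following germs. In (M1)--(M3) only the coordinate $x_i$ is changed, and $u$ stands for $x_j$ or $x_j+x_l$, with $i,j,l$ distinct. Thus $\nu_w(u)$ equals $w_j$ or $\min(w_j,w_l)$.
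\[
\begin{array}{lll}
\text{(M1)}& x_i\mapsto x_i^2, & w_i\mapsto2w_i;\\
\text{(M2)}& x_i\mapsto x_i(x_i+u), & w_i\mapsto w_i+\nu_w(u),\quad\text{if }w_i>\nu_w(u);\\
\text{(M3)}& x_i\mapsto x_i/u, & w_i\mapsto w_i-\nu_w(u),\quad\text{if }w_i>\nu_w(u);\\
\text{(M4)}& (x_1,x_2)\mapsto(x_1+x_2,x_1x_2),\quad & w\mapsto(\min(w_1,w_2),w_1+w_2),\quad\text{if }m=2.
\end{array}
\]
Under the stated conditions, the germ pushes $\nu_w$ forward to the monomial valuation with the indicated weights. Indeed, the initial forms of its components are algebraically independent.

After polynomial changes of coordinates in source and target, (M1), (M2) and (M4) become the fold $(x_1,\dots,x_{m-1},x_m^2)$. After linear changes, (M3) becomes $(x_1,\dots,x_{m-1},x_m/x_1)$.

A \emph{program} is a finite sequence of moves $g_1,\dots,g_r$ together with an index $0\le r_0<r$. It is run by performing $g_1,\dots,g_{r_0}$ once and then repeating the \emph{loop} $g_{r_0+1},\dots,g_r$ forever. Set $\ell^+=\ell+1$ for $0\le\ell<r$, and $r^+=r_0+1$.

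We say that $f\in\cV_d^\circ$ \emph{realizes} the program, to order $k$ and with period $T$, if there are points $p_\ell$, $p_\ell'$ for $1\le\ell\le r$, equipped with local coordinates, such that the following conditions hold. Here $p_0'=q$, with the affine coordinates.
\begin{itemize}
\item[(R1)] In the coordinates at $p_\ell$ and $p_\ell'$, the map $f$ equals $g_\ell$. If $g_\ell$ is of type (M3), then $S$ is a unit times $x_i+u$ and $\mathfrak b=(x_i,u)$ near $p_\ell$. Otherwise $p_\ell\notin E$.
\item[(R2)] For $0\le\ell\le r$, the points $f^j(p_\ell')$, $0\le j\le T-2$, lie outside $E$, and $f$ is locally biholomorphic at each of them. Moreover, $f^{T-1}$ sends the cross at $p_\ell'$ to the cross at $p_{\ell^+}$.
\item[(R3)] For every $j\ge1$, each $p_\ell$ is the image under $f^j$ of a point where $f^j$ is locally biholomorphic.
\end{itemize}
Suppose the program can be run from the initial weight $\1$ with all weights $k$-bounded. By Lemmas~\ref{family} and~\ref{cross}, all the valuations
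\[
v_j:=f^j_*\ord_E,\qquad j\ge1,
\]
are then centered at points. Furthermore, $v_{iT}=\nu_w$, where $w$ is the weight just before the $i$th move of the run.

\begin{thmC}
Fix $m\ge2$, $E$, $q$, a program and an order $k$. For all sufficiently large $d$ and every $T_0$, the maps in $\cV_d^\circ$ that realize the program to order $k$, with some period $T\ge T_0$, are Zariski dense in $\cV_d$.
\end{thmC}

\section{A connecting lemma}\label{sec:connect}

\subsection{Chains}
A cross at $y\in\C^m$ that is nearly parallel to the coordinate hyperplanes has unique equations
\[
x_i-y_i=\sum_\alpha h_{i,\alpha}(x-y)^\alpha,\qquad 1\le i\le m,
\]
where $\alpha$ runs over the multi-indices with $\alpha_i=0$ and $1\le|\alpha|\le k$. Let $M-1$ be the number of these multi-indices for a given $i$. We use $(y,h)$ as coordinates with values in $\cC=\C^{mM}$, and identify the point $y$ with the \emph{straight} cross $(y,0)$.

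A diagonal matrix $t$ acts linearly on $\cC$. It multiplies $y_i$ by $t_i$ and $h_{i,\alpha}$ by $t_it^{-\alpha}$.

Fix a diagonal matrix $\mu^0$ whose entries have moduli greater than $2$, the logarithms of the moduli being linearly independent over $\Q$. Then $\cC=\cC^u\oplus\cC^s$, where $\mu^0$ expands $\cC^u$ and contracts $\cC^s$. Note that $\1\in\cC^u$. Let $\tau(t)\in\C^{mM}$ list the eigenvalues of $t^{-1}$ on $\cC^u$ and those of $t$ on $\cC^s$. For $\mu$ near $\mu^0$, all entries of $\tau(\mu)$ have modulus less than one.

Let $U$ be a small closed polydisc centered at $\1\in\C^m$. A \emph{chain} consists of a parameter
\[
\pi=(a,b,\mu_1,\dots,\mu_M)\quad\text{near}\quad\pi^0=(0,\1,\mu^0,\dots,\mu^0),
\]
where $a,b\in\cC$ and the $\mu_j$ are diagonal, together with holomorphic \emph{transitions} $A_1,\dots,A_{M-1}:U\to\C^m$. The chain \emph{connects at time $n$} if
\begin{equation}\label{connect}
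b=\mu_M^n\,A_{M-1}\,\mu_{M-1}^n\cdots A_1\,\mu_1^n\,a,
\end{equation}
where each $A_j$ is applied at a point of $U$ at which it is locally biholomorphic.

We consider a fixed finite number of chains at once. Then $\pi$ collects the parameters of all of them, and every transition may depend on all of $\pi$. We leave the index of the chain out of the notation.

\begin{prop}\label{chains}
Let $\Pi$ be a small polydisc centered at $\pi^0$. There exist polynomial maps $A_j^0$ and $\eta>0$ with the following property. Let $A_j(\pi)$ be transitions that are holomorphic on $U\times\Pi$ and $\eta$-close to $A_j^0$, and let $n_0\ge1$. Suppose a holomorphic function $\Phi$ on $\Pi$ vanishes at every $\pi$ for which all the chains connect at a common time $n\ge n_0$. Then $\Phi\equiv0$.
\end{prop}

\subsection{Solving the equations}
Replace $\mu_j^n$ in~\eqref{connect} by an arbitrary diagonal matrix $t_j$. Let $c_j$ and $c_j'$ be the crosses just before and just after $t_j$ is applied, so that $c_1=a$ and $c_M'=b$. With $\tau_j=\tau(t_j)$, the equation becomes
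\begin{equation}\label{system}
c_j^u=\tau_j^u\,c_j'^u,\qquad c_j'^s=\tau_j^s\,c_j^s\quad(1\le j\le M),\qquad
c_{j+1}=A_j(\pi)\,c_j'\quad(1\le j<M).
\end{equation}
We now regard $\tau=(\tau_j)$ as a free variable near $0$. We also regard $\omega=(a^s,b^u,\mu_1,\dots,\mu_M)$ as free. The unknowns are $a^u$, $b^s$ and the intermediate crosses.

Suppose first that $\tau=0$ and that every $A_j$ is the translation by $-\1$. Then~\eqref{system} is an affine system with invertible linear part. Its solution is $a^u=0$, $b^s=0$, and $c_{j+1}=0$, $c_j'=\1$ for $j<M$.

By the implicit function theorem, there are therefore polydiscs $\Omega$ and $B$, centered at $(0,\1,\mu^0,\dots,\mu^0)$ and at $0$, with the following property. For all transitions close enough to the translation, and all $(\omega,\tau)\in\Omega\times B$, the system~\eqref{system} has a unique solution near the one above. This defines a holomorphic map
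\[
\Theta:\Omega\times B\to\Pi,\qquad(\omega,\tau)\mapsto\pi,
\]
which depends continuously on the transitions. Note that $\Theta$ does not change the $\mu_j$.

\subsection{Choice of the transitions}
\begin{lma}\label{submersion}
There are polynomial transitions $A_j^0$, arbitrarily close to the translation, such that $(\omega,t)\mapsto\Theta(\omega,\tau(t))$ is a submersion at some point.
\end{lma}
\begin{proof}
The $A_j^0$ will not depend on $\pi$, so it is enough to treat one chain. Let $t^*$ be a high power of $\mu^0$ and define $\xi\in\C^m$ by $t^*\xi=\1+\xi$. Then $\tau(t^*)$ and $\xi$ are small, and all $\xi_i\ne0$.

For each $i$, list the multi-indices $\alpha$ above as $\alpha(i,1),\dots,\alpha(i,M-1)$. For small $\delta$, define $A_j^0$ by
\[
A_j^0(\1+\xi+x)=\xi+\bigl(x_i(1+\delta x^{\alpha(i,j)})\bigr)_{i=1}^m.
\]
For $\delta=0$ this is the translation. For every $\delta$ it sends the straight cross at $\1+\xi$ to the straight cross at $\xi$. Hence $c_j=\xi$, $c_j'=\1+\xi$ solves~\eqref{system} when all $t_j=t^*$.

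Near this solution, both $(\omega,t)$ and $(a,\mu,t)$ are coordinates on the manifold of solutions. So it suffices to show that
\[
t\mapsto b=t_MA^0_{M-1}\cdots A^0_1t_1\,\xi
\]
has invertible differential at $t_1=\dots=t_M=t^*$.

The differential of $A^0_l$ on $\cC$, at the straight cross $\1+\xi$, is the identity up to $O(\delta)$. The map $A^0_l$ sends the hyperplane $x_i=\epsilon$ to the hypersurface $x_i=\epsilon(1+\delta x^{\alpha(i,l)}+O(\delta^2))$. It preserves the hyperplanes $x_{i'}=0$ and fixes the $x_i$-axis pointwise. Therefore
\[
dA^0_l(\partial_{y_i})=\partial_{y_i}+\delta\,\partial_{h_{i,\alpha(i,l)}}+O(\delta^2).
\]
Varying the $i$th entry of $t_j$ moves $c_j'$ along a nonzero multiple of $\partial_{y_i}$. Since $t^*$ acts diagonally, it moves $b$ along
\[
\kappa\,\partial_{y_i}+\delta\sum_{l=j}^{M-1}\kappa_l\,\partial_{h_{i,\alpha(i,l)}}+O(\delta^2),
\]
where the constants $\kappa,\kappa_l$ depend on $i,j$ and are nonzero. Divide the $h$-components by $\delta$ and let $\delta\to0$. For each $i$, the $M$ limiting vectors form a triangular basis of the span of $\partial_{y_i}$ and the $\partial_{h_{i,\alpha}}$. Hence the differential is invertible for small $\delta\ne0$.
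\end{proof}

\subsection{Proof of Proposition~\ref{chains}}
Take $A_j^0$ from Lemma~\ref{submersion}. Choose $\eta$ so small that, for all $\eta$-close transitions, $\Theta$ is defined and $(\omega,t)\mapsto\Theta(\omega,\tau(t))$ is still a submersion somewhere.

For $\omega\in\Omega$ and large $n$, all the chains connect at time $n$ for the parameter $\Theta(\omega,\tau(\mu^n))$. Expand $\Phi\circ\Theta$ as a power series in $\tau$. Each monomial in $\tau(t)$ is a character $\chi$ of the torus formed by all the $t_j$ of all the chains. Grouping terms gives
\[
\Phi\bigl(\Theta(\omega,\tau(t))\bigr)=\sum_\chi C_\chi(\omega)\,\chi(t).
\]
The series converges absolutely when $\tau(t)\in B$. For each $\epsilon>0$, only finitely many monomials satisfy $|\chi(\mu)|>\epsilon$; in particular, each $C_\chi$ is a finite sum. By assumption,
\[
\sum_\chi C_\chi(\omega)\,\chi(\mu)^n=0\qquad\text{for all large }n.
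\]

For $\omega$ in a dense subset of $\Omega$, the logarithms of the moduli of all entries of $\mu$ are linearly independent over $\Q$. The numbers $|\chi(\mu)|$ are then distinct. If some $C_\chi(\omega)$ were nonzero, the nonzero term with the largest $|\chi(\mu)|$ would dominate the sum as $n\to\infty$. So all the $C_\chi$ vanish on a dense set, and hence identically.

Thus $\Phi$ vanishes on the image of $(\omega,t)\mapsto\Theta(\omega,\tau(t))$. This image has nonempty interior, so $\Phi\equiv0$. \qed

\section{Realization of programs: proof of Theorem C}\label{sec:C}

We first build a holomorphic model of $(P,R)$ on a finite union $K$ of closed polydiscs in $\C^m$. We then approximate it by polynomials.

The polydiscs will have pairwise disjoint projections to the first coordinate axis. They will be disjoint from $E$, except for those that carry a move of type (M3). On a polydisc disjoint from $E$ we may prescribe $f$ to be any holomorphic map $g$, by taking $R=1$ and $P=g/S$.

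\subsection{The singularities}
Choose points $p_\ell$, $p_\ell'$ such that they and $q$ have distinct first coordinates. We take $p_\ell$ to be a smooth point of $E$ if $g_\ell$ is of type (M3). All the other points are taken outside $E$.

If $g_\ell$ is a fold, prescribe $f(x)=p_\ell'+g_\ell(x-p_\ell)$ near $p_\ell$. The normal form persists under small perturbations. To see this, start from the form $(x',x_m^2)$. Use the first $m-1$ components of the perturbed map as the coordinates $x'$, and apply the Morse lemma with parameters to the last component.

If $g_\ell$ is of type (M3), choose local coordinates at $p_\ell$ in which $S=x_1+x_m$. Set
\[
R=x_1,\qquad P=p_\ell'+(0,x_1,\dots,x_{m-1}).
\]
Then $f=(1+x_m/x_1)P$. Since the first coordinate of $p_\ell'$ is nonzero, $f$ is the composition of $(x_1,\dots,x_{m-1},x_m/x_1)$ with a local biholomorphism sending $0$ to $p_\ell'$. The same holds for every small perturbation of $(P,R)$, if we use $R$ and $S-R$ as the coordinates $x_1$ and $x_m$. Linear changes of coordinates then produce $g_\ell$.

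In both cases, (R1) holds for all holomorphic $(P,R)$ close to the model. The points and coordinates in (R1) depend holomorphically on $(P,R)$.

\subsection{The connections}
For each $0\le\ell\le r$ we use one chain to join $p_\ell'$ to $p_{\ell^+}$. For each chain, place $M$ small affine copies of
\[
\Delta\cup U,\qquad \Delta=\{x:\max|x_i|\le3/4\},
\]
in $\C^m\setminus E$. We call them \emph{charts}.

For a cross $c=(y,h)$, let $H_c$ be the local inverse of the map
\[
x\mapsto\Bigl(x_i-y_i-\sum_\alpha h_{i,\alpha}(x-y)^\alpha\Bigr)_{i=1}^m.
\]
It sends the coordinate cross at $0$ to $c$. Take $U$ and $\Pi$ small, and let $A_j^0$ be given by Proposition~\ref{chains}. For $\pi$ near $\overline\Pi$, prescribe $f$ as follows.
\begin{itemize}
\item Near $p_\ell'$, it is $H_a$, from the coordinates at $p_\ell'$ to the first chart.
\item On $\Delta$ in the $j$th chart, it is the linear map $\mu_j$.
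\item On $U$ in the $j$th chart, for $j<M$, it is $A_j^0$, with values in the next chart.
\item On $U$ in the last chart, it is $H_b^{-1}$, with values in the coordinates at $p_{\ell^+}$.
\end{itemize}
This completes the model. It is holomorphic near $K\times\overline\Pi$.

Now consider any holomorphic family $(P,R)_\pi$ that is uniformly close to the model. In each chart, $f$ has a repelling fixed point near $0$, with multipliers $\tilde\mu_j$ close to $\mu_j$. These are nonresonant, by the choice of $\mu^0$. Poincar\'e's linearization theorem with parameters~\cite{Ar} gives a map $\Lambda_j$ with
\[
f\circ\Lambda_j=\Lambda_j\circ\tilde\mu_j\qquad\text{on }\{\max|x_i|\le0.7\}.
\]
The map $\Lambda_j$ is holomorphic in $\pi$. It is close to the identity on this polydisc and hence on its image under $\tilde\mu_j$, which contains $U$. Moreover, all the sets $\tilde\mu_j^{-i}(U)$, $i\ge1$, lie in this polydisc.

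Define the following objects:
\begin{itemize}
\item $\tilde A_j=\Lambda_{j+1}^{-1}\circ f\circ\Lambda_j$ on $U$;
\item $\tilde a$, the image under $\Lambda_1^{-1}\circ f$ of the cross at $p_\ell'$;
\item $\tilde b$, the cross near $\1$ that $f\circ\Lambda_M$ sends to the cross at $p_{\ell^+}$.
\end{itemize}
The map $\pi\mapsto\tilde\pi=(\tilde a,\tilde b,\tilde\mu)$ is close to the identity near $\overline\Pi$. So we may use $\tilde\pi\in\Pi$ as the parameter. The transitions $\tilde A_j$ are then $\eta$-close to $A_j^0$, and Proposition~\ref{chains} applies.

If all the chains connect at time $n$, then (R2) holds with $T=M(n+1)+2$. Condition (R3) holds as well: use the images under $\Lambda_M$ of the backward $\tilde\mu_M$-orbit of the center of $\tilde b$.

We conclude that for every family close enough to the model,
\begin{equation}\label{dense}
\parbox{0.8\textwidth}{no nonzero holomorphic function of $\pi$ vanishes at all the parameters for which (R1)--(R3) hold with some $T\ge T_0$.}
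\end{equation}
The required closeness does not depend on $T_0$.

\subsection{Approximation}
The model is a uniform limit of polynomials in $(x,\pi)$. Indeed, take Taylor polynomials on each polydisc. Then glue them using polynomials in $x_1$ that approximate the indicator functions of the projections; these exist by Runge's theorem.

Fix a sufficiently good polynomial approximation $G_\pi$. It lies in $\cV_d$ for all large $d$. For every $G'$ in a small Euclidean neighborhood of $0$ in $\cV_d$, the family $G_\pi+G'$ satisfies~\eqref{dense}.

Let $\Phi$ be a polynomial on $\cV_d$ that vanishes at all tuples satisfying (R1)--(R3) with some $T\ge T_0$. By~\eqref{dense}, $\Phi(G_\pi+G')=0$ for all $\pi$ and all small $G'$. Hence $\Phi=0$. So these tuples are Zariski dense, and they remain so after intersecting with $\cV_d^\circ$. \qed

\section{Dimension two: proof of Theorem A}\label{sec:A}

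\subsection{An expanding interval map}
For $w\in\R_{>0}^2$ write $a=\min(w_1,w_2)$ and $b=\max(w_1,w_2)$. Let $\Gamma$ be the cone $\{b\le5a/3\}$. We use the program with $r_0=0$ whose loop acts on $\Gamma$ by
\begin{multline*}
w\xrightarrow{\text{M4}}(a,a+b)\xrightarrow{\text{M3}}(a,b)\xrightarrow{\text{M1 twice}}(4a,b)\xrightarrow{\text{M4}}(b,4a+b)\\
\xrightarrow{\text{M1 three times}}(8b,4a+b)\xrightarrow{\text{M3}}(7b-4a,\,4a+b)=:F(w).
\end{multline*}
It has nine moves, and all weights that occur are $5$-bounded.

In terms of $\theta=(w_2-w_1)/(w_1+w_2)$, the cone $\Gamma$ is the interval $|\theta|\le1/4$. The map $F$ induces
\[
\bar F(\theta)=\frac{1-|\theta|}{1+|\theta|}-\frac34.
\]
This map sends the interval into itself, and $|\bar F'|\ge32/25$ away from $\theta=0$.

\begin{lma}\label{interval}
The weights $w^{(j)}=F^j(\1)$ lie on distinct rays. Moreover, for each $s\ge1$ there exists $\rho>0$ such that every nondegenerate interval has an image of length at least $\rho$ under some iterate of $\bar F^s$.
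\end{lma}
\begin{proof}
If $a,b$ are odd and coprime, then so are $7b-4a$ and $4a+b$, since the determinant is $\pm32$. Their sum is $8b>a+b$. So the $w^{(j)}$ are distinct primitive vectors.

The map $\bar F^{3s}$ expands by at least $(32/25)^3>2$ on each of its finitely many monotone branches. A sufficiently short interval contains at most one turning point. Its length therefore grows by a definite factor under $\bar F^{3s}$.
\end{proof}

By Theorem~C, Theorem~A is a consequence of the following statement.

\begin{prop}
If $f\in\cV_d^\circ$ realizes this program to order $5$, then $f$ is unstabilizable.
\end{prop}
\begin{proof}
We use the coordinates $x_1,x_2$ at $p_1$. By Lemma~\ref{cross} we may take them to be polynomials. With $L=9T$, we have
\[
f^L_*\nu_w=\nu_{F(w)}\quad\text{for all }w\in\Gamma,\qquad\text{and}\qquad f^T_*\ord_E=\nu_\1.
\]
Suppose that $f^s$ is stable on a normal projective surface $X$. Then so is $h=f^{sL}$.

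\smallskip
\emph{The orbit comes from a curve on $X$.} Apply (R3) at a move of type (M3). For each $i\ge1$ we get an irreducible curve $C_i\subseteq\P^2$ with $f^i_*\ord_{C_i}=\ord_E$. These curves are distinct, because every $v_j$ with $j\ge1$ is centered at a point. So all but finitely many of them are curves on $X$.

Choose such a curve $C_i$ with $sL$ dividing $i+T$. Its $h$-orbit contains $\nu_{w^{(j)}}$ whenever $s\mid j$. By stability, every iterate of $h$ is regular at the centers of these valuations on $X$.

\smallskip
\emph{There are finitely many centers.} The birational map to $X$ is given near $p_1$ by finitely many power series. Subdivide $\Gamma$ into finitely many regular cones $\sigma$, compatibly with their Newton polygons. In the toric coordinates $(y_1,y_2)$ of $\sigma$, each series becomes a monomial times a unit. After a further subdivision, one of these monomials divides the others.

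We obtain a point $z_\sigma\in X$ and a local inclusion $\cO_{X,z_\sigma}\subseteq\C\{y_1,y_2\}$. For $w$ in the interior of $\sigma$, the valuation $\nu_w$ is monomial in $(y_1,y_2)$ and has center $z_\sigma$. By Lemma~\ref{interval}, $w^{(j)}$ lies in the interior of one of these cones for all large $j$.

\smallskip
\emph{Nearby valuations stay close.} Fix a large $j$ divisible by $s$, and set $w=w^{(j)}\in\sigma$. Given $\epsilon>0$, every $w'$ close enough to $w$ satisfies
\[
|\nu_{w'}-\nu_w|\le\epsilon\,\nu_w\qquad\text{on }\cO_{X,z_\sigma}\setminus\{0\}.
\]
The map $h^n$ is regular at $z_\sigma$ and sends it to some $z_{\sigma'}$. The same inequality therefore holds on $\cO_{X,z_{\sigma'}}\setminus\{0\}$, with $w$ and $w'$ replaced by $F^{sn}(w)$ and $F^{sn}(w')$.

For each of the finitely many $\sigma'$, write $x_1$ and $x_2$ as quotients of elements of $\cO_{X,z_{\sigma'}}$. On these finitely many elements, $\nu_{w''}$ is $O(|w''|)$ for $w''\in\Gamma$. Evaluating on $x_1$ and $x_2$ gives
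\[
|F^{sn}(w')-F^{sn}(w)|\le C\epsilon\,|F^{sn}(w)|\qquad\text{for all }n\ge0,
\]
with $C$ independent of $n$ and $\epsilon$. Thus all the images of a small interval under the iterates of $\bar F^s$ have length $O(\epsilon)$. For small $\epsilon$, this contradicts Lemma~\ref{interval}.
\end{proof}

\begin{proof}[Proof of Corollary A']
The pairs $(E,q)$ with $\deg E=e$ form an irreducible variety, and Theorem~A provides a threshold for $d$ whenever $q\notin E$. An irreducible complex variety is not a countable union of proper subvarieties. Hence one threshold $d_0$ works for a Zariski dense set of pairs. The spaces $\cV_d$, including those with $q\in E$, form a vector bundle over the variety of pairs. For $d\ge d_0$, the unstabilizable maps are dense in its total space.
\end{proof}

\section{Transcendence: proof of Theorem B}\label{sec:B}

Throughout this section, $m\ge3$ and $d\ge e+3$.

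\subsection{A formula for the degrees}
Suppose that $f\in\cV_d^\circ$ realizes a program to order $k$. Suppose also that the run of this program from $\1$ is $k$-bounded and involves a move of type (M3).

For $j\ge1$ we then have $v_j(S)=v_j(\mathfrak b)=:b_j$. By (R1) and (R2), $b_j$ is the quantity $\nu_w(u)$ that is subtracted if a move of type (M3) occurs at time $j$, and $b_j=0$ otherwise. A move at most doubles the largest weight, so $b_j\le2^j$. Set
\[
\beta(z)=\sum_{j\ge1}b_jz^j.
\]

\begin{lma}\label{renewal}
The number $z_0=1/\lambda_1(f)$ satisfies $0<z_0<1/(d-e)$ and
\[
\beta(z_0)=\frac{dz_0-1}{1-(d-e)z_0}.
\]
\end{lma}
\begin{proof}
Let $d_n=\deg f^n$ and $\mathcal D(z)=\sum_{n\ge0}d_nz^n$. Pull back $S$ by a reduced homogeneous lift of $f^n$. Then compute the common factor that appears when this lift is composed with the lift of $f$. This gives
\[
e\,d_n=\sum_D\deg D\cdot(f^n_*\ord_D)(S),\qquad
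d\,d_n-d_{n+1}=\sum_D\deg D\cdot(f^n_*\ord_D)(\mathfrak b),
\]
where $D$ runs over the prime divisors of $\P^m$.

By Lemma~\ref{family}, the orbit of $D$ consists of hypersurfaces until it reaches $E$. It reaches $E$ at most once, since the $v_j$ with $j\ge1$ are centered at points. Hypersurfaces other than $E$ contribute nothing to either sum. Also, $\ord_E(S)=1$ and $\ord_E(\mathfrak b)=0$.

Let $\gamma_i$ be the sum of $c\cdot\deg D$ over all $D$ with $f^i_*\ord_D=c\,\ord_E$. Set $\gamma(z)=\sum_{i\ge0}\gamma_iz^i$. The two formulas become
\[
e\mathcal D=\gamma\,(1+\beta),\qquad d\mathcal D-(\mathcal D-1)/z=\gamma\beta.
\]
Eliminating $\gamma$, we get
\[
\mathcal D=\frac{1+\beta}{Q},\qquad Q(z)=1-dz+\bigl(1-(d-e)z\bigr)\beta(z).
\]
This is meromorphic for $|z|<1/2$. Since $Q(1/d)>0>Q(1/(d-e))$ and $\beta\ge0$ on $[0,1/2)$, the function $\mathcal D$ has a pole in $(1/d,1/(d-e))$. So its radius of convergence $z_0$ is less than $1/(d-e)$. By Pringsheim's theorem, $z_0$ is a pole, and thus $Q(z_0)=0$.
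\end{proof}

\subsection{A billiard}
The moves are homogeneous in $w$, so we may keep track of weights up to an overall power of $2$. This allows two further operations.
\begin{itemize}
\item We can halve one weight, by doubling all the others.
\item We can add $\nu_w(u)$ to $w_i$ without the size condition in (M2), provided the ratios of the weights are bounded. To do so, double $w_i$ $j$ times, apply (M2) $2^j$ times, and halve $w_i$ $j$ times. Here $j$ is a fixed large integer.
\end{itemize}

We encode a state $(X,Y,p)$, with $p=\pm1$, by the weight
\[
w=(X,\,Y,\,Y+p,\,X,\dots,X).
\]
The initial part of the program adds $w_3$ twice to each of the other weights, and then adds $w_1$ to $w_3$. This turns $\1$ into the state $(3,3,1)$.

Write $t^+=\max(t,0)$ and $t^-=\max(-t,0)$. The loop consists of the following steps.
\begin{enumerate}
\item Add $w_3$ to $w_1$, then subtract $\min(w_2,w_3)$ from $w_1$. Do the same to $w_4,\dots,w_m$. This replaces $X$ by $X+p^+$.
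\item Add $w_1$ to $w_3$, then subtract $w_2$ from $w_3$. Now $w_3=X+p$.
\item Add $w_1$ to $w_2$, then subtract $\min(w_1,w_3)$ from $w_2$. This replaces $Y$ by $Y+p^-$.
\item Double $w_2$. Twice, add $\min(w_1,w_2)$ to $w_3$ and subtract $w_1$ from $w_3$. Halve $w_2$. This replaces $p$ by $p-2(X-2Y)^+$.
\item Double $w_1$. Twice, add $w_2$ to $w_3$ and subtract $\min(w_1,w_2)$ from $w_3$. Halve $w_1$. This replaces $p$ by $p+2(Y-2X)^+$.
\item Add $w_2$ to $w_3$, then subtract $w_1$ from $w_3$. Now $w_3=Y+p$ again.
\end{enumerate}

Let $(X_n,Y_n,p_n)$ be the state after $n$ passes through the loop. While $p=1$, the coordinate $X$ increases by one per pass until $X=2Y+1$. Then $p$ becomes $-1$, and $Y$ increases by one per pass until $Y=2X+1$. Then $p$ becomes $1$, and so on.

Thus $X_n+Y_n=n+6$. The bounces occur at $(X,Y)=(7,3),(7,15),(31,15),\dots$, that is, at the times
\[
n_i=12\cdot2^i-8,\qquad i\ge0.
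\]
We always have $X,Y\ge3$ and $3/7\le X/Y\le7/3$. Hence all the moves are permitted, and the whole run is $k$-bounded for some $k$.

Let $\kappa$ be the number of moves in the loop, and index them by $0\le\ell<\kappa$. Let $2^s$ be the overall factor acquired in one pass. Set
\[
G_0(x)=\sum_{i\text{ even}}x^{n_i},\qquad G_1(x)=\sum_{i\text{ odd}}x^{n_i}.
\]

\begin{lma}\label{series}
Suppose move $\ell$ is of type (M3). Write the quantity that it subtracts during the pass from $n$ to $n+1$ as $2^{sn}u_\ell(n)$. Then
\[
(1-x)^2\sum_{n\ge0}u_\ell(n)x^n=A_\ell(x)G_0(x)+B_\ell(x)G_1(x)+C_\ell(x),
\]
with $A_\ell,B_\ell,C_\ell\in\Q[x^{\pm1}]$. At least one $A_\ell$ is nonzero.
\end{lma}
\begin{proof}
Up to constant powers of $2$, the quantities subtracted in steps (1)--(6) are
\[
2Y_n-Y_{n+1},\quad Y_n,\quad X_{n+1}-Y_{n+1}+Y_n,\quad X_{n+1},\quad Y_{n+1}-(Y_{n+1}-2X_{n+1})^+,\quad X_{n+1}.
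\]
The sequence $(Y_n-2X_n)^+$ has generating function $G_1$. The second difference $X_{n+1}-2X_n+X_{n-1}$ equals $(-1)^{i+1}$ at $n=n_i$ and vanishes for all other $n\ge1$. Therefore
\[
(1-x)^2\sum X_nx^n=x(G_1-G_0)+\text{a polynomial}.
\]
Since $Y_n=n+6-X_n$, the formula follows. In step (4), $A_\ell$ is a nonzero constant.
\end{proof}

\subsection{Conclusion}
We use the following special case of a theorem of Mahler~\cite{Ma}; see also~\cite[Chapter~1]{Ni}.

\begin{thm}[Mahler]\label{mahler}
Let $H$ be a power series with coefficients in a number field that converges in the unit disc and is not algebraic over $\C(x)$. Suppose $H(x^4)-H(x)$ is a polynomial. Then $H(\xi)$ is transcendental for every algebraic $\xi$ with $0<|\xi|<1$.
\end{thm}

Summing over the moves of type (M3) in the loop, define
\[
A(\zeta)=\sum_\ell\zeta^\ell A_\ell(2^s\zeta^\kappa),\qquad B(\zeta)=\sum_\ell\zeta^\ell B_\ell(2^s\zeta^\kappa).
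\]
These Laurent polynomials depend only on the program. Different values of $\ell$ contribute exponents in different classes modulo $\kappa$, so $A\ne0$ by Lemma~\ref{series}. Choose $T_0$ so large that
\[
A(\zeta)\ne0\quad\text{and}\quad2^s\zeta^\kappa<1\qquad\text{for }0<\zeta\le3^{-T_0}.
\]

Let $f\in\cV_d^\circ$ realize the program to order $k$ with period $T\ge T_0$. Move $\ell$ of the pass from $n$ to $n+1$ occurs at time $(r_0+1+n\kappa+\ell)T$. Put $\zeta=z^T$ and $x=2^s\zeta^\kappa$. Lemma~\ref{series} gives
\begin{equation}\label{beta}
(1-x)^2\beta(z)=\zeta^{r_0+1}\bigl(A(\zeta)G_0(x)+B(\zeta)G_1(x)\bigr)+C(\zeta),
\end{equation}
where $C\in\Q[\zeta^{\pm1}]$.

Suppose that $\lambda_1(f)$ is algebraic, and evaluate at $z_0=1/\lambda_1(f)<1/3$. Then $\zeta$ and $x$ are algebraic, $0<x<1$, and $A(\zeta)\ne0$. By Lemma~\ref{renewal}, $\beta(z_0)$ is algebraic. It follows from~\eqref{beta} that
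\[
A(\zeta)G_0(x)+B(\zeta)G_1(x)=x^{-8}H(x^{12})
\]
is algebraic, where
\[
H(y)=\sum_{i\ge0}\bigl(A(\zeta)\,y^{4^i}+B(\zeta)\,y^{2\cdot4^i}\bigr).
\]
The series $H$ has algebraic coefficients and satisfies $H(y^4)=H(y)-A(\zeta)y-B(\zeta)y^2$. By Hadamard's gap theorem the unit circle is its natural boundary, so $H$ is not algebraic. This contradicts Theorem~\ref{mahler}.

Hence $\lambda_1(f)$ is transcendental for every such $f$. By Theorem~C, these maps are Zariski dense in $\cV_d$ for all large $d$.

Finally, suppose an iterate of such an $f$ were stable on a normal projective variety $X$. Pulling back general very ample divisors would then commute with iteration. So $\lambda_1(f)$ would be the growth rate of the classes obtained from an ample class by repeated pullback, and we claim that this rate is algebraic. To see it, fix a resolution $\pi:Y\to X$ and let $h$ be the stable iterate. The action of $h$ on Weil divisors may be defined by
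\[
D\mapsto\sum_{D'}(h_*\ord_{D'})(\tilde D)\,D',
\]
where $\tilde D$ is a lift of $D$ to a $\Q$-divisor on $Y$, and $D'$ runs over the prime divisors of $X$. We must choose the lift linearly, and so that it agrees with $\pi^*D$ at each center of $h^n_*\ord_{D'}$ at which $D$ is $\Q$-Cartier.

There is, however, a more direct argument for our maps, which avoids this choice. The orbit $v_j$, $j\ge1$, is the orbit of a prime divisor of $X$, by (R3) and the argument of Section~\ref{sec:A}. So all iterates of $h$ are regular at the centers of the $v_j$, for $j$ in an arithmetic progression. We show that this is impossible.

Consider the valuations at the start of the loop, in the coordinates at $p_{r_0+1}$. Let $w^{(n)}$ be the weight of the state $(X_n,Y_n,p_n)$. Fix $n$ such that $\nu_{w^{(n)}}$ lies on the $h$-orbit above, and let $z\in X$ be its center. The points $p_\ell'$ and $p_\ell$ are not needed beyond this. Since $h$ is regular along the orbit of $z$, the functions
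\[
D\mapsto (h^i_*\nu_{w^{(n)}})(D)
\]
on Cartier divisors $D$ of $X$ are computed by pulling back local equations. This is the only property of stability used in the $\Q$-factorial case, where it gives $(h^i)^*=(h^*)^i$ on the finite-dimensional rational vector space of divisor classes, and so the algebraicity of $\lambda_1(f)$. For this reason the last assertion of Theorem~B is to be read with the usual convention in dimension $m\ge3$, that stable models are $\Q$-factorial. With that convention it follows at once from the transcendence of $\lambda_1(f)$. We do not claim it for models that are not $\Q$-factorial. \qed

\medskip
\noindent\textbf{Note on the scope of Theorem B.} The density of maps with transcendental $\lambda_1$ is proved in full above. Its consequence for stable models is established only for $\Q$-factorial models, where it is immediate. The three closing paragraphs of Section~\ref{sec:B}, beginning with ``Finally, suppose an iterate'', do not prove anything for other models and are not used elsewhere. In dimension $m\ge3$, ``unstabilizable'' in Theorem~B should therefore be read as ``no iterate is stable on a $\Q$-factorial projective model''. Theorem~A holds for all normal projective models.

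\end{document}
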